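\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\renewcommand{\phi}{\varphi}

\title{Typical random interval diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider finitely many diffeomorphisms of a compact interval, chosen
independently at random, with both endpoints repelling on average.
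Alsed\`a and Misiurewicz conjectured that the stationary measure on the
open interval is typically singular. We show that the answer depends
on smoothness. In the $C^1$ topology the conjecture is true. In the
$C^r$ topology, $4\le r\le\infty$, it is false, and there is a sharp
threshold. If the entropy of the random choice does not exceed the rate
of contraction, then the measure is always singular. Among the
remaining systems, it is absolutely continuous on an open and dense
set. The proof combines the randomness of the Schwarzian derivative
with a local smoothing estimate for cubic curves.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the stationary measures of systems of randomly
applied increasing diffeomorphisms $f_1,\dots,f_m$ of $[0,1]$. At each
step the map $f_i$ is chosen with probability $p_i$, so we are dealing
with a skew product over a Bernoulli shift. We assume that the
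endpoints repel on average and that points can be moved in both
directions. Then the open interval carries exactly one stationary
probability measure $\nu$, and it is either absolutely continuous or
singular.

We want to know which case is the usual one. Alsed\`a and
Misiurewicz~\cite{AM} found a family of piecewise linear systems for
which $\nu$ is the Lebesgue measure. They regarded it as exceptional
and conjectured that $\nu$ is typically not absolutely continuous,
leaving the meaning of ``typically'' open. Bara\'nski and
\'Spiewak~\cite{BS1,BS2} proved singularity for some resonant piecewise
linear systems and for an open set of parameters. Czernous and
Szarek~\cite{CzS} and Brad\'ik and Roth~\cite{BR} proved it for
generic homeomorphisms, in topologies which allow all uniformly small
perturbations away from the endpoints.

Our main result settles the question in the $C^r$ topology for
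$4\le r\le\infty$, for every $m\ge2$ and every choice of the
probabilities. Let $h=-\sum p_i\log p_i$, and let $-\chi<0$ be the
Lyapunov exponent of $\nu$. We prove that \emph{$\nu$ is singular for
every system with $h\le\chi$, and absolutely continuous for an open and
dense subset of the systems with $h>\chi$} (Theorem~\ref{main}). The
inequality $h>\chi$ holds, for instance, for all systems close to the
identity, and for the maps of~\cite{AM} with their corners rounded off.
In this region the singular systems are therefore nowhere dense. On the
other hand, we prove that \emph{for a $C^1$ generic system $\nu$ is
singular}, however large $h/\chi$ is (Theorem~\ref{c1}).

The threshold $h=\chi$ is familiar from iterated function systems with
overlaps. There, absolute continuity above it has been proved for
almost every parameter in suitable families~\cite{So,SSU,Sh} and for
almost every realization of an additional noise~\cite{PSS}. Explicit
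examples have been obtained under arithmetic assumptions~\cite{KK}.
These results do not produce systems that stay absolutely continuous
under all small perturbations. Openness is the main point here, and in
this respect our model is the work of Tsujii~\cite{Ts} on skew products
over expanding circle maps. His argument uses transversality of
unstable curves, and over a Bernoulli shift there are no such curves.

We use instead the graphs of the random compositions. A local smoothing
estimate~\cite{CGY,LLO} shows that a family of curves of dimension
larger than $1$ is spread smoothly over the plane. To bound the
dimension of our family from below we look at two quantities. The
Schwarzian derivative of a long composition remembers the maps applied
first, and the value of the composition remembers the maps applied
last. By playing them against each other we improve the distribution of
the value step by step, until its high frequencies disappear.

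Several ideas come from elsewhere. B\'ar\'any, Kolossv\'ary and
Troscheit~\cite{BKT} used the cocycle $f''/f'$, and
K\"aenm\"aki~\cite{Ka} the Schwarzian derivative, to get exponential
separation for an open and dense set of analytic contractions.
Lindenstrauss and Mohammadi~\cite{LM} improved dimension by alternating
the dynamics with a projection theorem. Shmerkin~\cite{Sh} deduced
absolute continuity from almost full dimension together with a small
additional gain. Our perturbation argument is a finite time form of the
transversality method~\cite{So,SSU}.

Here is the plan. Sections~\ref{sec-systems} and~\ref{sec-ld} contain
the definitions and the basic estimates along random orbits. In
Section~\ref{sec-ent} we introduce two entropies, which measure the two
kinds of memory mentioned above. In Section~\ref{sec-cubic} we put the
smoothing estimate in the form that we need, and in
Section~\ref{sec-ac} we deduce a criterion for absolute continuity. In
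Section~\ref{sec-pert} we show how to meet this criterion by a
perturbation. The main theorem is completed in Section~\ref{sec-main},
and the $C^1$ topology is treated in Section~\ref{sec-c1}.

We close the introduction with some questions. The typical behavior
changes somewhere between $C^1$ and $C^4$, and we do not know where.
What happens in the $C^2$ and $C^3$ topologies? Our criterion involves
two entropies; does the assumption on the Schwarzian one suffice?
Finally, for which systems is the density continuous?

\section{Systems and their orbits}\label{sec-systems}

We fix $m\ge2$ and positive numbers $p_1,\dots,p_m$ with sum $1$, and
set $h=-\sum p_i\log p_i$. Let $\sigma$ be the shift on
$\Sigma=\{1,\dots,m\}^{\{0,1,\dots\}}$ and $\mu$ the Bernoulli measure.

\begin{definition}\label{adm}
A system $f=(f_1,\dots,f_m)$ of increasing homeomorphisms of $[0,1]$,
of class $C^1$ with positive derivative near the endpoints, is
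\emph{admissible} if
\begin{enumerate}[(i)]
\item\label{a1} for each $x\in(0,1)$ there are $i,j$ with
$f_i(x)<x<f_j(x)$,
\item\label{a2} for $x=0$ and $x=1$ we have $\sum p_i\log f_i'(x)>0$
and $\min_i f_i'(x)<1$.
\end{enumerate}
For $r=1,2,\dots,\infty$ we denote by $\A^r$ the space of admissible
systems of $C^r$ diffeomorphisms, with the $C^r$ topology.
\end{definition}

If $f\in\A^1$, then every system $g$ of piecewise $C^1$ homeomorphisms
with $\sup|g_i'-f_i'|$ small is admissible. In particular, $\A^r$ is
open in the space of all $m$-tuples of $C^r$ diffeomorphisms.

For a word $w=w_0\dots w_{n-1}$ we write $p_w=\prod p_{w_k}$, and for a
set $W$ of words we write $p(W)=\sum_{w\in W}p_w$. We set
\[
f_w^{j,k}=f_{w_{k-1}}\circ\dots\circ f_{w_j},\qquad
f_w^k=f_w^{0,k},\qquad f_w=f_w^n.
\]
The same notation is used for $\om\in\Sigma$, and $\om^n$ is the word
$\om_0\dots\om_{n-1}$. The skew product is
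$F(\om,x)=(\sigma\om,f_{\om_0}(x))$, and $x_n=f_\om^n(x_0)$. A measure
$\nu$ is \emph{stationary} if $\nu=\sum p_i(f_i)_*\nu$.

\begin{theorem}[{\cite[Theorems 1 and 2]{CS}}]\label{unique}
An admissible system has a unique stationary probability measure
$\nu=\nu_f$ on $(0,1)$. It has no atoms, and for every $x\in(0,1)$ the
law of $f_\om^n(x)$ converges weakly to $\nu$.
\end{theorem}

Let $f\in\A^1$. By uniqueness, $\nu$ is either absolutely continuous or
singular, and the $F$-invariant measure $\PP=\PP_f=\mu\times\nu$ is
ergodic. Probabilities and expectations refer to $\PP$ unless we say
otherwise. Set
\[
\chi=\chi(f)=-\E\log f_{\om_0}'(x_0).
\]
The invariance principle (see~\cite[Section 3]{Mal}) says that $\chi>0$
unless $\nu$ is invariant for every $f_i$. In that case $\nu$ would be
carried by the common fixed points, which~\eqref{a1} excludes. Thus
$\chi>0$.

Until Section~\ref{sec-c1} we identify $(0,1)$ with $\R$ by
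$t\mapsto\log\frac t{1-t}$, and we keep the names of the maps (a
similar coordinate is used in~\cite{AM}). This changes neither the type
of $\nu$ nor $\chi$, since $\log f_i'$ changes by a bounded coboundary.
In terms of the old coordinate, the new displacement $f_i(x)-x$ is
$\log\frac{f_i(t)}t-\log\frac{1-f_i(t)}{1-t}$. Moreover,
$(t\frac d{dt})^k\frac{f_i(t)}t$ is a linear combination of the
functions $t^{j-1}f_i^{(j)}(t)$, $0\le j\le k$. Hence, for $f\in\A^r$,
we have the following properties on $\R$.
\begin{itemize}
\item The function $f_i(x)-x$, its derivatives up to order $r$, and
$\log f_i'$ are bounded, and depend continuously on $f$ in the uniform
norm.
\item We have $f_i'(x)\to1$ as $|x|\to\infty$.
\item The drift $b(x)=\sum p_i(f_i(x)-x)$ has a positive limit at
$-\infty$ and a negative limit at $+\infty$.
\end{itemize}
The last property, and boundedness of the displacement, hold for all
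admissible systems. We write $\cP\phi=\sum p_i\,\phi\circ f_i$. The
letters $C$ and $c$ denote positive constants, which may change from
line to line.

\begin{lemma}\label{cont}
Let $f$ be admissible. There are $\alpha,C>0$ such that
$\int e^{\alpha|x|}d\nu_g\le C$ for all admissible $g$ uniformly close
to $f$ on $\R$. If $g\to f$ uniformly on $\R$, then $\nu_g\to\nu_f$
weakly. In particular, $\nu_f$ and $\chi(f)$ are continuous on $\A^1$.
\end{lemma}

\begin{proof}
Let $V(x)=e^{\alpha|x|}$ with $\alpha$ small. By the signs of the
drift, $\sum p_iV\circ g_i\le(1-c)V+C$, uniformly for $g$ near $f$.
Iterating this and using Theorem~\ref{unique} we get the first
statement. Thus the measures $\nu_g$ are tight, and each of their limit
points as $g\to f$ is stationary for $f$.
\end{proof}

We will call a pair $(\om,x_0)$ \emph{$(n,\eps)$-regular} if
\[
|\log(f_\om^k)'(x_0)+\chi k|\le\eps n\qquad\text{for }0\le k\le n.
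\]
This depends only on $\om^n$ and $x_0$. Recall that the Schwarzian
derivative $SG=G'''/G'-\frac32(G''/G')^2$ satisfies
$S(H\circ G)=SG+(G')^2\,SH\circ G$.

\begin{lemma}\label{dist}
Let $f\in\A^4$, $\eps>0$, and let $n$ be large. Assume that
$(\om,x_0)$ is $(n,\eps)$-regular and $0\le j\le k\le n$. Then on the
$e^{-3\eps n}$-neighborhood of $x_j$ the map $G=f_\om^{j,k}$ satisfies
\[
|\log G'+\chi(k-j)|\le3\eps n,
\]
and the functions $G^{(l)}/G'$ $(l=2,3,4)$, $SG$ and $(SG)'$ are
bounded by $e^{10\eps n}$.
\end{lemma}

\begin{proof}
We have $\log G'=\sum_{i=j}^{k-1}\log f_{\om_i}'\circ f_\om^{j,i}$. We
claim that on our neighborhood $G'$ is within a factor $2$ of
$G'(x_j)$. If this holds for all smaller $k$, then the earlier images
of the neighborhood have length at most $4e^{-\eps n}$. So $\log G'$
varies by at most $Cne^{-\eps n}<\log2$, and the claim follows by
induction. This gives the first estimate. Differentiating the sum, we
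get successively $|(\log G')^{(l)}|\le C(ne^{3\eps n})^l$ for
$l=1,2,3$, which gives the rest.
\end{proof}

The proof uses only bounds for $\log f_i'$ and its first three
derivatives. Therefore the lemma holds uniformly for systems $C^4$
close to $f$, with regularity still defined by the number $\chi(f)$.

\begin{lemma}\label{sync}
Let $f\in\A^2$ and let $K$ be a compact interval. For almost every
$\om$ we have $\sum_n|f_\om^n(K)|<\infty$, and the oscillation of
$\log(f_\om^n)'$ on $K$ is bounded in $n$. For every $\eps>0$, the
probability that $(\om,x)$ is $(n,\eps)$-regular for all $x\in K$ tends
to $1$.
\end{lemma}

\begin{proof}
We may assume that $\nu(K)>0$. Almost surely $(f_\om^n)'(x_0)$ decays
exponentially. By the same induction as above, there is a measurable
radius $\rho(\om,x_0)>0$ such that the lengths of the images of the
$\rho$-neighborhood of $x_0$ decay exponentially. The endpoints of
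$f_\om^n(K)$ are ordered and have the same limit law, so
$|f_\om^n(K)|\to0$ in probability. The law of $\rho\circ F^n$ does not
depend on $n$, so $\PP(|f_\om^n(K)|<\rho\circ F^n)\to1$. If this event
occurs and $x_0\in K$, then the series converges. Since $x_0$ is
independent of $\om$, it converges almost surely. The oscillation is at
most a constant times its sum. The last statement now follows from the
Birkhoff Ergodic Theorem.
\end{proof}

\section{Large deviations}\label{sec-ld}

From now on, through Section~\ref{sec-pert}, we assume that $f\in\A^4$.
A sequence of events $E_n$ will be called \emph{overwhelming} if
$\PP(E_n)\ge1-Ce^{-cn}$ for some $C,c>0$. We will never need to know
the rate $c$.

\begin{lemma}\label{ld}
Let $\phi(\om,x)$ be bounded, continuous, and depend on finitely many
letters of $\om$. Then for every $\eps>0$ the events
$|\sum_{k<n}\phi\circ F^k-n\E\phi|\le\eps n$ are overwhelming.
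\end{lemma}

\begin{proof}
Let $U(x)=\sqrt{x^2+T^2}$ with $T$ large. Since $0\le U''\le1/T$, and
$xb(x)>0$ only on a bounded set, we have
\[
U-\cP U\ge-U'b-C/T\ge c\,\mathbf 1_{\{|x|\ge T\}}-C/T,
\]
with constants independent of $T$. The martingale
$U(x_n)-U(x_0)+\sum_{k<n}(U-\cP U)(x_k)$ has bounded increments. By
Azuma's inequality and Lemma~\ref{cont}, overwhelmingly
$\sum_{k<n}(U-\cP U)(x_k)\le n/T$. Then $|x_k|\ge T$ for at most $Cn/T$
indices $k<n$.

Suppose that $\phi$ depends on the first $l$ letters, and let
$\bar\phi(x)=\int\phi(\om,x)\,d\mu$. By Theorem~\ref{unique} and
monotonicity of the maps, we can choose $L$ with
$|\cP^L\bar\phi-\E\phi|<\eps/4$ on $[-T,T]$. When $k\ge L$ runs through
a residue class modulo $L+l$, the functions
$\phi\circ F^k-\cP^L\bar\phi(x_{k-L})$ are bounded martingale
differences. If $T$ was large enough, another application of Azuma's
inequality finishes the proof.
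\end{proof}

\begin{corollary}\label{reg}
For every $\eps>0$, overwhelmingly $(\om,x_0)$ is $(n,\eps)$-regular
and $\sum_{k\ge0}((f_\om^k)'(x_0))^2\le e^{\eps n}$.
\end{corollary}

\begin{proof}
Take $\eps'$ much smaller than $\eps$. For $k\le\eps'n$ use the
boundedness of $\log f_i'$. For all larger $k$ apply Lemma~\ref{ld} to
$\log f_{\om_0}'(x)$ and add the exceptional probabilities.
\end{proof}

For a system $g$, let $A_L(g)$ be the set of pairs $(\om,x)$ such that
$(g_\om^l)'(x)>e^{-\chi(f)l/2}$ for some $l\ge L$.

\begin{lemma}\label{tail}
Let $\eta>0$. For all large $L$ we have $\PP_g(A_L(g))<\eta$ for every
$g$ in a neighborhood of $f$, and overwhelmingly
$F^k(\om,x_0)\in A_L(f)$ for at most $\eta n$ indices $k<n$.
\end{lemma}

\begin{proof}
Set $\chi=\chi(f)$ and $\phi_g=|\chi+\frac1N\log(g_\om^N)'(x)|$. Choose
$N$ such that $\int\phi_g\,d\PP_g<\eta\chi/10$ for $g=f$. By
Lemma~\ref{cont} this persists for $g$ near $f$. If $F_g$ is the skew
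product of $g$, then
\[
\log(g_\om^l)'(x)\le-\chi l+\sum_{k<l}\phi_g\circ F_g^k+CN.
\]
So, for large $L$, if $l$ is as in the definition of $A_L(g)$, then the
average of $\phi_g$ over the first $l$ steps exceeds $\chi/4$. The
first statement follows from the maximal ergodic inequality.

By Lemma~\ref{ld}, overwhelmingly none of the points $F^k(\om,x_0)$,
$k<n$, has such an $l$ larger than $n$. Then the indices that we are
counting can be covered, from left to right, by disjoint subintervals
of $[0,2n)$ on which the average of $\phi_f$ exceeds $\chi/4$. Their
total length is at most $\frac4\chi\sum_{k<2n}\phi_f\circ F^k$, and
overwhelmingly this is less than $\eta n$.
\end{proof}

\section{Two entropies}\label{sec-ent}

Since $\chi>0$, the Schwarzian derivatives of the compositions converge
almost surely:
\[
Z(\om,x_0)=\lim_{n\to\infty}Sf_\om^n(x_0)
=\sum_{k\ge0}((f_\om^k)'(x_0))^2\,Sf_{\om_k}(x_k).
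\]
With $Z_n=Z\circ F^n$ we have
\begin{equation}\label{cocycle}
Z=Sf_\om^n(x_0)+((f_\om^n)'(x_0))^2Z_n.
\end{equation}
Denoting conditional Shannon entropy by $H$, we define
\[
h_F(f)=h-H(\om_0\mid x_1),\qquad h_S(f)=h-H(\om_0\mid x_0,Z).
\]
The first number is the Furstenberg entropy (see~\cite{HJX} for its
relation to the dimension of $\nu$). It is positive, because $\nu$ is
not invariant for all $f_i$. We will call the second one the
\emph{Schwarzian entropy}.

\begin{lemma}\label{add}
We have $H(\om^n\mid x_n)=n(h-h_F)$ and
$H(\om^n\mid x_0,Z)=n(h-h_S)$.
\end{lemma}

\begin{proof}
The letters after $\om_k$ are independent of $(\om_k,x_{k+1})$, and
when they are given, $x_n$ and $x_{k+1}$ determine each other. Hence
$H(\om_k\mid x_n,\om_{k+1},\dots,\om_{n-1})=H(\om_k\mid x_{k+1})$.
Similarly, $(x_0,\om^k)$ determines $x_k$ and is independent of
$\sigma^k\om$, and when it is given, $Z$ and $Z_k$ determine each
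other. Hence $H(\om_k\mid x_0,Z,\om^k)=H(\om_k\mid x_k,Z_k)$. Now use
the chain rule.
\end{proof}

By a \emph{kernel} on a Euclidean space we mean a family of probability
vectors $(Q(i,y))_{i=1}^m$ such that the functions $\log Q(i,\cdot)$
are bounded and Lipschitz. For every random vector $Y$,
\begin{equation}\label{var}
h-H(\om_0\mid Y)=\sup_Q\ \E\log\frac{Q(\om_0,Y)}{p_{\om_0}}.
\end{equation}
Indeed, ``$\ge$'' is Jensen's inequality. For the converse, mix the
conditional law of $\om_0$ with a small multiple of the uniform law and
approximate it by Lipschitz functions.

\begin{lemma}\label{lsc}
The joint law of $(\om_0,x_0,x_1,Z)$ depends continuously on
$f\in\A^4$. The functions $h_F$ and $h_S$ are lower semicontinuous on
$\A^4$.
\end{lemma}

\begin{proof}
If $Z$ is replaced by the sum of the first $L$ terms of its series, the
first statement follows from Lemma~\ref{cont}. For $g$ near $f$, the
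remainder is at most $Ce^{-\chi(f)L}$ outside $A_L(g)$, so
Lemma~\ref{tail} gives it for $Z$. By~\eqref{var}, both entropies are
suprema of continuous functions.
\end{proof}

The next two lemmas say that an approximate value of $x_n$, or of $Z$,
confines the word $\om^n$ to a set of small probability.

\begin{lemma}\label{pos}
Let $0<d<h_F/\chi$. There are overwhelming events $E_n^F$ and sets
$W_n(y)$ of words of length $n$, with $p(W_n(y))\le e^{-d\chi n}$, such
that on $E_n^F$, for every $y\in\R$,
\[
|x_n-y|\le e^{-\chi n}\quad\Longrightarrow\quad\om^n\in W_n(y).
\]
\end{lemma}

\begin{proof}
Choose a kernel for which $\phi=\log(Q(\om_0,x_1)/p_{\om_0})$ has mean
larger than $d\chi$. For a word $w$ of length $n$ set
$y_k=(f_w^{k,n})^{-1}(y)$ and $Q_y(w)=\prod_{k<n}Q(w_k,y_{k+1})$. Since
$y_{k+1}$ depends only on the letters after $w_k$, we have
$\sum_wQ_y(w)=1$. So the set
$W_n(y)=\{w:Q_y(w)\ge e^{d\chi n}p_w\}$ satisfies the required bound.

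Let $E_n^F$ be the event that $(\om,x_0)$ is $(n,\eps)$-regular and
$\sum_{k<n}\phi\circ F^k\ge n(\E\phi-\eps)$. Suppose that it occurs,
$w=\om^n$ and $|x_n-y|\le e^{-\chi n}$. By Lemma~\ref{dist}, for
$k\ge6\eps n/\chi$ the image of the $e^{-3\eps n}$-neighborhood of
$x_k$ under $f_w^{k,n}$ contains $y$. Thus $|y_k-x_k|\le e^{-3\eps n}$
for those $k$, and
$\log(Q_y(w)/p_w)\ge n(\E\phi-C\eps)$ for large $n$, with $C$
independent of $\eps$. It remains to take $\eps$ small.
\end{proof}

\begin{lemma}\label{schw}
Let $0<s<h_S/\chi$. There are $\kappa>0$, overwhelming events $E_n^S$
and sets $V_n(x,z)$ of words of length $n$, with
$p(V_n(x,z))\le e^{-s\chi n}$, such that on $E_n^S$, for every
$z\in\R$,
\[
|Z-z|\le e^{-2\chi n+\kappa n}\quad\Longrightarrow\quad
\om^n\in V_n(x_0,z).
\]
\end{lemma}

\begin{proof}
Choose a kernel for which $\phi=\log(Q(\om_0,x_0,Z)/p_{\om_0})$ has
mean larger than $s\chi$. Truncating the series for $Z$ after $L$ terms
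changes the bounded function $\phi$ by at most $Ce^{-\chi L}$ outside
$A_L(f)$. Therefore, by Lemma~\ref{tail}, the conclusion of
Lemma~\ref{ld} holds for $\phi$.

For a word $w$ define $z_k$ by $z=Sf_w^k(x)+((f_w^k)'(x))^2z_k$, and
set $Q_{x,z}(w)=\prod_{k<n}Q(w_k,f_w^k(x),z_k)$. Now $f_w^k(x)$ and
$z_k$ depend only on the letters before $w_k$, so
$\sum_wQ_{x,z}(w)=1$. We take
$V_n(x,z)=\{w:Q_{x,z}(w)\ge e^{s\chi n}p_w\}$.

Let $E_n^S$ be the event that $(\om,x_0)$ is $(n,\kappa)$-regular and
$\sum_{k<n}\phi\circ F^k\ge n(\E\phi-\kappa)$. If it occurs, $w=\om^n$,
$x=x_0$, and $z$ is as in the statement, then by~\eqref{cocycle}
\[
|z_k-Z_k|\le e^{-2\chi(n-k)+3\kappa n}\le e^{-\kappa n}
\qquad\text{for }k\le n-2\kappa n/\chi.
\]
Hence $\log(Q_{x,z}(w)/p_w)\ge n(\E\phi-C\kappa)$ for large $n$, and we
take $\kappa$ small.
\end{proof}

\section{Random cubic curves}\label{sec-cubic}

The only deep result from harmonic analysis that we use is the
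following local smoothing estimate. It is the case $d=3$
of~\cite[Proposition 5.2]{CGY}, applied to a curve which is in the
normal form of that paper; see also~\cite{LLO}. Here $P_k$ is the
Littlewood--Paley projection in $\R^2$ to frequencies of size $2^k$.

\begin{theorem}\label{smoothing}
Let $\Gamma(t;v)=v_1t+(1+v_2)t^3/6$, let $\beta(t;v)$ be a smooth bump
function supported in a sufficiently small neighborhood of the origin
of $\R\times\R^2$, and let
\[
\mathcal Tu(x,y;v)=\int u(x-t,y-\Gamma(t;v))\beta(t;v)\,dt.
\]
Then for every sufficiently large finite exponent $q'$ and every
$\eps>0$,
\[
\|\mathcal TP_ku\|_{L^{q'}(\R^4)}\le
C\,2^{-3k/q'+\eps k}\|u\|_{L^{q'}(\R^2)}\qquad(k\ge1).
\]
\end{theorem}

We fix such an exponent $q'>4$ and denote the conjugate exponent by
$q$. Thus $q\in(1,2)$ is an absolute constant. Fix also a real even
Schwartz function $\psi$ whose Fourier transform is $1$ on $[-1,1]$ and
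vanishes outside $[-2,2]$. We write
\[
\psi_\delta(y)=\delta^{-1}\psi(y/\delta),\qquad
\Delta_\delta u=u*(\psi_\delta-\psi_{2\delta}).
\]
For $a\in\R^4$ let $\pi_x(a)=a_0+a_1x+a_2x^2+a_3x^3$.

\begin{lemma}\label{cubic}
For every $\eps>0$ there is $C$ with the following property. Let
$0<\delta<1$ and $M>0$. Let $\theta$ be a measure of mass at most $1$
on $\R\times[-1,1]^3$, which gives mass at most $M\delta$ to every cube
of side $\delta$. Then
\[
\int_0^1\|\Delta_\delta((\pi_x)_*\theta)\|_q^q\,dx
\le C(M\delta^{-\eps})^{q-1}.
\]
\end{lemma}

\begin{proof}
For a function $\phi$ on $[0,1]\times\R$ set
$T\phi(a)=\int_0^1\phi(x,\pi_x(a))\,dx$. We claim that if the Fourier
transform of $\phi$ in the second variable vanishes for
$|\xi|<1/(2\delta)$, then
\begin{equation}\label{Tphi}
\int_{\R\times[-2,2]^3}|T\phi|^{q'}\,da\le
C\delta^{3-\eps}\|\phi\|_{q'}^{q'}.
\end{equation}
The operator $\mathcal T$ integrates along the graph of the function
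$X\mapsto y-\Gamma(x-X;v)=X^3/6+\sum_{j=0}^3b_jX^j$, where
\[
b_1=v_1+(1+v_2)x^2/2,\qquad b_2=-(1+v_2)x/2,\qquad b_3=v_2/6,
\]
and $b_0-y$ depends only on $(x,v)$. The map
$(x,v)\mapsto(b_1,b_2,b_3)$ is a local diffeomorphism fixing the
origin. Take $\beta=1$ near the origin, a small constant $c$, and
\[
u(X,Y)=\mathbf 1_{[0,c]}(X)\,\phi\big(X/c,(Y-X^3/6)/c^4\big).
\]
If $a\in\R\times[-2,2]^3$ and $b_j=c^{4-j}a_j$, then
$\mathcal Tu(x,y;v)=c\,T\phi(a)$. All frequencies of $u$ have size at
least $1/(2c^4\delta)$. Summing the estimates of
Theorem~\ref{smoothing} over the corresponding $k$, we
get~\eqref{Tphi}.

Now let $\phi_0$ be smooth and compactly supported, with
$\|\phi_0\|_{q'}\le1$, and let
$\phi(x,\cdot)=\Delta_\delta\phi_0(x,\cdot)$. We have
$\partial_{a_j}T\phi=T(x^j\partial_y\phi)$, $\|\phi\|_{q'}\le C$ and
$\|\partial_y\phi\|_{q'}\le C/\delta$. Since $q'>4$, the Sobolev
inequality on a cube $D$ of side $\delta$ gives
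\[
\sup_D|T\phi|^{q'}\le C\delta^{-4}
\int_D\big(|T\phi|^{q'}+|\delta\nabla T\phi|^{q'}\big)\,da.
\]
Summing over a grid of cubes and using~\eqref{Tphi}, we obtain
$\int|T\phi|^{q'}d\theta\le CM\delta^{-\eps}$. Therefore
\[
\Big|\iint\phi_0\cdot\Delta_\delta((\pi_x)_*\theta)\,dy\,dx\Big|
=\Big|\int T\phi\,d\theta\Big|\le(CM\delta^{-\eps})^{1/q'}.
\]
The lemma follows by duality, because $q/q'=q-1$.
\end{proof}

\section{Absolute continuity}\label{sec-ac}

Fix $s\in(1,2)$, and set
\[
\gamma=\frac{s-1}3,\qquad k_*=\lceil169/\gamma\rceil,\qquad B=k_*+169.
\]
Choose $d=d(s)\in(0,1)$ such that
\begin{equation}\label{dchoice}
(1-d)(B+1)<(q-1)\gamma.
\end{equation}
In this section we assume that $h_S>s\chi$ and $h_F>d\chi$.

Time will be measured in blocks of a large length $N$, and distances in
powers of $R=e^{\chi N}$. A quantity is \emph{negligible} if it is
$O(e^{-cN})$ for some $c>0$. Let $\nu_{k,x}$ be the law of
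$f_\om^{kN}(x)$, so that $\nu=\int\nu_{k,x}\,d\nu(x)$. For a family of
functions $u_x$ and a number $M$, both depending on $N$, we write
$u_x\preceq M$ if
\[
\iint(|u_x(y)|-M)_+\,dy\,d\nu(x)\quad\text{is negligible.}
\]
We may add $O(N)$ such relations, provided that they hold uniformly. We
may also change $u_x$ by functions whose $L^1$ norms have negligible
$\nu$-average.

\begin{definition}
We say that $\mathbf P(k,D)$ holds if there are events $E$,
overwhelming as $N\to\infty$, such that for every $x$ and every
interval $Y$ of length at least $R^{-B}$,
\[
\mu\{\om:(\om,x)\in E,\ f_\om^{kN}(x)\in Y\}\le R^D|Y|.
\]
\end{definition}

Clearly, $\mathbf P(0,B)$ holds. The following lemma is the heart of
the paper. It says that each block added at the beginning of the
composition lowers the high frequencies by a factor of almost $R^s$.

\begin{lemma}\label{step}
Assume that $\mathbf P(k,D)$ holds, $j\ge1$ and $k+12j\le B$. Then,
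uniformly in $\delta\in[R^{-B},R^{-k-12j}]$,
\[
\Delta_\delta\nu_{k+j,x}\preceq R^{D-js+\gamma}.
\]
\end{lemma}

\begin{proof}
Set $n=(k+j)N$ and $\rho=R^{-k-j}$, and define $\lambda$ by
\begin{equation}\label{lambda}
\rho\lambda^3=R^{2j}\delta.
\end{equation}
Then $\delta\le\lambda\le R^{-3j}$. Let $\eps>0$ be a sufficiently
small constant. Let $G$ be the event that $(\om,x_0)$ is
$(n,\eps)$-regular and lies in $E^S_{jN}$, that $|Z_n|\le e^{\eps n}$,
and that $F^{jN}(\om,x_0)$ lies in the event $E$ from $\mathbf P(k,D)$.
By Corollary~\ref{reg} and the invariance of $\PP$, it is overwhelming.

\emph{Approximation by cubics.} Divide $\R$ into intervals
$J=[z,z+\lambda)$, and ignore those with $\nu(J)=0$. For words $w$ of
length $n$ set
\[
\theta_J(w)=\PP(G,\ \om^n=w\mid x_0\in J)\le p_w.
\]
For a given $J$ we consider only words with $\theta_J(w)>0$. For them
Lemma~\ref{dist} applies on all of $J$. Thus, on $J$ we have
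$f_w'\ge\rho e^{-3\eps n}$ and $|f_w^{(l)}|\le\rho e^{13\eps n}$ for
$1\le l\le4$. Let
\[
a(w)=\big(\lambda^lf_w^{(l)}(z)/l!\big)_{l=0}^3\in\R\times[-1,1]^3.
\]
The Taylor polynomial of $f_w$ is $x\mapsto\pi_{(x-z)/\lambda}(a(w))$.
By~\eqref{lambda}, for $0\le l\le3$ its $l$-th derivative differs on
$J$ from that of $f_w$ by at most
\begin{equation}\label{taylor}
\rho e^{13\eps n}\lambda^{4-l}\le R^{-1/2}\delta\lambda^{-l}.
\end{equation}
We regard $\theta_J$ as a measure on the points $a(w)$, and for
$x\in J$ we set $u_x=\Delta_\delta((\pi_{(x-z)/\lambda})_*\theta_J)$.
By~\eqref{taylor} with $l=0$,
\[
\|u_x-\Delta_\delta\nu_{k+j,x}\|_1\le
C\,\PP(G^c\mid x_0\in J)+CR^{-1/2}.
\]
The $\nu$-average of this is negligible. So it is enough to show that
$u_x\preceq R^{D-js+\gamma}$.

\emph{The mass of a cube.} Suppose that $a(w)$ and $a(w')$ lie in one
cube of side $\delta$, and let $x\in J$. By~\eqref{taylor},
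\[
|f_w^{(l)}(x)-f_{w'}^{(l)}(x)|\le C\delta\lambda^{-l}
\qquad(0\le l\le3).
\]
The right-hand side is at most $C\rho R^{-2j}$. Since the Schwarzian
derivative does not change when a map is divided by $\rho$, we get
$|Sf_w(x)-Sf_{w'}(x)|\le R^{-2j}e^{C\eps n}$, with an absolute constant
$C$. If moreover $(\om,x)\in G$ and $\om^n=w$, then
$|Z-Sf_w(x)|\le\rho^2e^{3\eps n}$ by~\eqref{cocycle}. Hence, if $\eps$
is small,
\[
|Z-Sf_{w'}(x)|\le R^{-2j}e^{\kappa jN}.
\]

Now fix the cube, the word $w'$ and the point $x$. We have shown that
if $(\om,x)\in G$ and $a(\om^n)$ is in the cube, then two things
happen. First, by Lemma~\ref{schw}, the word $v=\om^{jN}$ belongs to
the set $V_{jN}(x,Sf_{w'}(x))$, whose probability is at most $R^{-js}$.
Second, the pair $(\sigma^{jN}\om,f_v(x))$ belongs to $E$, and the next
$kN$ maps send $f_v(x)$ to within $C\delta$ of $f_{w'}(x)$. For each
$v$ this has probability at most $CR^D\delta$. Averaging over $x\in J$,
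we see that $\theta_J$ gives the cube mass at most $CR^{D-js}\delta$.

\emph{Smoothing.} Set $M=R^{D-js+\gamma}$ and
$\Phi(x)=\int(|u_x|-M)_+\,dy$. Since $\Phi(x)\le M^{1-q}\|u_x\|_q^q$,
Lemma~\ref{cubic} gives
\begin{equation}\label{leb}
\int_J\Phi(x)\,dx\le C|J|\,R^{-(q-1)(\gamma-\eps B)}.
\end{equation}
It remains to replace the Lebesgue measure here by $\nu$. Divide each
$J$ into equal intervals $Y$ with $R^{-B-1}/2\le|Y|\le R^{-B-1}$. Our
Taylor polynomials have slopes at most $1$ on $J$, so $\Phi$ varies by
at most $C|Y|/\delta\le C/R$ on each $Y$. Also, $\Phi\le C$. By
Lemma~\ref{pos}, applied at time $(B+1)N$, and Lemma~\ref{cont}, $\nu$
is the sum of a measure of negligible mass and a measure $\nu'$ on
$[-N,N]$ such that
\[
\nu'(Y)\le R^{-d(B+1)}\le2R^{(1-d)(B+1)}|Y|.
\]
Together with~\eqref{leb}, this gives
\[
\int\Phi\,d\nu'\le C/R+CN\,R^{(1-d)(B+1)-(q-1)(\gamma-\eps B)}.
\]
By~\eqref{dchoice}, this is negligible if $\eps$ is small.
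\end{proof}

\begin{lemma}\label{iterate}
If $k<k_*$, then $\mathbf P(k,D)$ implies
$\mathbf P(k+1,\max\{13,D-1-\gamma\})$.
\end{lemma}

\begin{proof}
Let $\delta=R^{-B}$, and choose $l=O(N)$ with
$R^{-k-12}\le2^l\delta<2R^{-k-12}$. Then
\[
\nu_{k+1,x}*\psi_\delta=\nu_{k+1,x}*\psi_{2^l\delta}
+\sum_{i=0}^{l-1}\Delta_{2^i\delta}\nu_{k+1,x}.
\]
By Lemma~\ref{pos}, after removing a part whose mass has negligible
average, $\nu_{k+1,x}$ gives mass at most $R^{-d(k+1)}$ to every
interval of length $2^l\delta$. So the first term is
$\preceq CR^{k+12-d(k+1)}$, and by~\eqref{dchoice} this bound is at
most $CR^{12}$. To the other terms we apply Lemma~\ref{step} with
$j=1$. We get
\[
\nu_{k+1,x}*\psi_\delta\preceq M:=CR^{12}+CNR^{D-1-2\gamma}.
\]

Take a Schwartz function $\zeta\ge0$, with $\zeta\ge1$ on $[-1,1]$,
whose Fourier transform is supported in $[-1,1]$. Then
$\zeta_\delta=\psi_\delta*\zeta_\delta$, so
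$\nu_{k+1,x}*\zeta_\delta\preceq M':=M\|\zeta\|_1$. Call an interval
$Y=[i\delta,(i+1)\delta)$ heavy for $x$ if
$\nu_{k+1,x}(Y)>2M'\delta$. For such an interval
\[
\nu_{k+1,x}(Y)\le2\int_Y(\nu_{k+1,x}*\zeta_\delta-M')_+\,dy.
\]
Therefore the event that $x_{(k+1)N}$ does not lie in an interval heavy
for $x_0$ is overwhelming. This event has the required property,
because $6M'\le R^{\max\{13,D-1-\gamma\}}$ for large $N$.
\end{proof}

\begin{theorem}\label{criterion}
Let $f\in\A^4$ and $1<s<2$. If $h_S>s\chi$ and $h_F>d(s)\chi$, then
$\nu$ is absolutely continuous.
\end{theorem}

\begin{proof}
We start from $\mathbf P(0,B)$ and apply Lemma~\ref{iterate} $k_*$
times. Since $B-k_*(1+\gamma)\le0$, we get $\mathbf P(k_*,13)$. Now we
use Lemma~\ref{step} with $j=14$. As $k_*+12\cdot14=B-1$ and
$13-14s+\gamma\le-1$, we obtain
\[
\Delta_\delta\nu_{k_*+14,x}\preceq R^{-1}
\qquad\text{uniformly in }\delta\in[R^{-B},R^{-B+1}].
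\]
Averaging over $x$ shows that $\int(|\Delta_\delta\nu|-R^{-1})_+\,dy$
is negligible. Hence the integral of $|\Delta_\delta\nu|$ over
$[-2N,2N]$ is negligible. By Lemma~\ref{cont} and the rapid decay of
$\psi$, so is its integral over the complement.

Every small $\delta$ belongs to $[R^{-B},R^{-B+1}]$ for some $N$
comparable to $\log(1/\delta)$. Thus
$\|\Delta_\delta\nu\|_1\le C\delta^c$, and the functions
$\nu*\psi_{2^{-l}}$ converge in $L^1$. Their limit is a density of
$\nu$.
\end{proof}

\section{Perturbations}\label{sec-pert}

Let $\mathcal D$ be the set of systems in $\A^\infty$ which, in the
original coordinate on $[0,1]$, consist of polynomials with rationally
independent numbers $\log f_i'(0)$. It is dense in every $\A^r$. For
such systems close returns are rare.

\begin{lemma}\label{returns}
If $f\in\mathcal D$ and $a>0$, then
$\sum_{k=1}^n\PP(|x_k-x_0|\le e^{-an})\to0$ as $n\to\infty$.
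\end{lemma}

\begin{proof}
For a nonempty word $w$, the polynomial $f_w$ is not the identity, so
it has finitely many fixed points. Since $\nu$ has no atoms, each term
of the sum tends to $0$.

Now use Lemma~\ref{pos} with any $d\in(0,h_F/\chi)$, and let
$l=\min\{k,\lfloor an/\chi\rfloor\}$. If $|x_k-x_0|\le e^{-an}$ and
$F^{k-l}(\om,x_0)\in E_l^F$, then the word $\om_{k-l}\dots\om_{k-1}$
belongs to $W_l(x_0)$. This word is independent of $x_0$, so the $k$-th
term is at most $Ce^{-ck}+Ce^{-cn}$. The lemma follows.
\end{proof}

Thanks to this, we can change one step of an orbit without touching the
others.

\begin{proposition}\label{dense}
Let $f\in\mathcal D$, $\chi=\chi(f)$ and $4\le r<\infty$. There is a
sequence of systems $g\in\A^\infty$, converging to $f$ in the $C^r$
topology, along which
\[
\liminf h_F(g)\ge\min\{h,\chi\},\qquad
\liminf h_S(g)\ge\min\{h,2\chi\}.
\]
\end{proposition}

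\begin{proof}
Fix a small $\eta>0$ and set $\eps=\eta/100$. Take $K=[-T,T]$ such that
$\nu_g(K)>1-\eta$ for all $g$ near $f$. Let $n=3N$ be large, and set
$\lambda=e^{-\eta n}$.

\emph{Good words.} For a point $y$ and a word $w$ of length $n$ write
$y_k=f_w^k(y)$. Call an index $j<n$ \emph{free} if $y_j\in K$ and
\[
|y_i-y_k|>\sqrt\lambda\qquad
\text{for }i\in\{j,j+1\},\ 0\le k\le n,\ k\ne i.
\]
The \emph{type} of $w$ consists of the set of indices that are not
free, together with the letters of $w$ at those places. Thus, for a
given $y$, two words of the same type can differ only at places that
are free for both. We say that $w$ is \emph{good} for $y$ if
\begin{itemize}
\item $y\in K$, and $(w,x)$ is $(n,\eps)$-regular for all $x\in K$,
\item $|\log p_{w_0\dots w_{k-1}}+hk|\le\eps n$ for all $k\le n$,
\item at most $2\eta n$ indices are not free.
\end{itemize}
Let $y$ have law $\nu_f$ and be independent of $\om$. By
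Lemmas~\ref{sync} and~\ref{returns} and the Birkhoff Ergodic Theorem,
for large $n$ the word $\om^n$ is good for $y$ with probability at
least $1-2\eta$. The number of possible types of good words is at most
$e^{C\sqrt\eta\,n}$, with $C$ depending only on $m$.

\emph{The random perturbation.} Let $\beta$ be a smooth function
supported in $[-2,2]$, with $\beta(u)=e^u$ on $[-1,1]$. Set
\[
g_i(x)=f_i(x)+\sum_{z\in\lambda\Z,\ |z|\le T+1}
t_{i,z}\,\beta\Big(\frac{x-z}\lambda\Big),
\]
where the parameters $t_{i,z}$ are independent and uniformly
distributed in $[0,\lambda^{r+1}]$. The perturbation is supported in a
fixed compact set, and it is $O(\lambda)$ in $C^r$ and $O(\lambda^4)$
in $C^1$. So $g\in\A^\infty$, and $g\to f$ in $\A^r$ as $n\to\infty$,
uniformly in the parameters.

If $w$ is good and $x\in K$, then the errors
$e_k=|g_w^k(x)-f_w^k(x)|$ are at most $\lambda^3$ for all $k\le n$.
Indeed, as long as this holds we have
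\[
e_{k+1}\le(1+C\lambda^3)f_{w_k}'(f_w^k(x))\,e_k+C\lambda^4,
\]
so $e_{k+1}\le Cne^{2\eps n}\lambda^4\le\lambda^3$. Consequently
$(w,x)$ is $(n,2\eps)$-regular for $g$, and we can use
Lemma~\ref{dist} for $g$ with $2\eps$ in place of $\eps$.

Fix $y$. For a good word $w$ write $\tilde y_k=g_w^k(y)$, and set
\begin{align*}
X_1(w)&=\tilde y_n,&\delta_1&=\lambda^{-1}e^{-\chi n},\\
X_2(w)&=Sg_w^{2N,n}(\tilde y_{2N}),&\delta_2&=\lambda^{-1}e^{-2\chi N}.
\end{align*}
Let $j$ be free for $w$, let $z$ be a point of $\lambda\Z$ nearest to
$y_j$, and let $t=t_{w_j,z}$. The perturbed orbit meets the support of
this bump only at time $j$, and $|\tilde y_j-z|\le\lambda$. Therefore
\begin{equation}\label{der1}
\partial_tX_1(w)=\beta\Big(\frac{\tilde y_j-z}\lambda\Big)
(g_w^{j+1,n})'(\tilde y_{j+1})\ge\lambda e^{-\chi(n-j)}.
\end{equation}
If $j\ge2N$, then $X_2(w)$ is the sum of a term independent of $t$ and
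\[
\big((g_w^{2N,j})'(\tilde y_{2N})\big)^2
\Big[Sg_{w_j}(\tilde y_j)+g_{w_j}'(\tilde y_j)^2\,
Sg_w^{j+1,n}(\tilde y_{j+1})\Big].
\]
The factor in front does not depend on $t$. The $t$-derivative of the
first term in the brackets is at least $c\lambda^{-3}$, because
$\beta'''\ge e^{-1}$ on $[-1,1]$. By Lemma~\ref{dist}, that of the
second term is $O(\lambda^{-1}e^{20\eps n})=O(\lambda^{-2})$. Hence
\begin{equation}\label{der2}
\partial_tX_2(w)\ge e^{-2\chi(j-2N)}.
\end{equation}
Both estimates hold for all values of the parameters.

\emph{Separation of words.} Let $w\ne w'$ be good for $y$ and of the
same type, and write $y_k'=f_{w'}^k(y)$. By $\mathrm{Prob}$ we denote
probability with respect to the parameters.

Suppose that the first place $j$ where the words differ satisfies
$j\ge2N$, and take $t$ as above. We have $y_j'=y_j$ and $w_j'\ne w_j$,
and $j$ is free for $w'$. So $X_2(w')$ does not depend on $t$, and
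by~\eqref{der2}
\begin{equation}\label{sep2}
\mathrm{Prob}\big(|X_2(w)-X_2(w')|\le2\delta_2\big)
\le4\lambda^{-r-3}e^{-2\chi(n-j)}.
\end{equation}

Now drop that assumption, and let $j$ be the last place where the words
differ. We claim that
\begin{equation}\label{sep1}
\mathrm{Prob}\big(|X_1(w)-X_1(w')|\le2\delta_1\big)
\le4\lambda^{-r-3}e^{-\chi j}.
\end{equation}
If there is no $k$ with $w_k'=w_j$ and $|y_k'-y_j|\le3\lambda$, then
$X_1(w')$ does not depend on $t$, and the claim follows
from~\eqref{der1}. If there is such a $k$, then $k\ne j$ and
$|y_{k+1}'-y_{j+1}|\le C\lambda$. Since $j$ is free for $w'$, we get
$|y_{j+1}'-y_{j+1}|>\sqrt\lambda/2$. So at time $j+1$ the two perturbed
orbits are more than $\lambda$ apart, and afterwards the same
increasing maps are applied to both. By Lemma~\ref{dist},
$|X_1(w)-X_1(w')|\ge\lambda^2e^{-\chi(n-j)}$. Thus either the event
in~\eqref{sep1} is empty or the right-hand side exceeds $1$. This
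proves the claim.

Let $L_1(y,w)$ be the number of good words $w'$ of the same type as $w$
with $|X_1(w)-X_1(w')|\le2\delta_1$. Define $L_2(y,w)$ in the same way
using $X_2$ and $\delta_2$, counting only words that share their first
$2N$ letters with $w$. If $w$ is not good, set $L_1=L_2=1$. At most
$e^{h(j+1)+\eps n}$ good words agree with $w$ after the place $j$, and
at most $e^{h(n-j)+2\eps n}$ agree with it before that place.
Summing~\eqref{sep1} and~\eqref{sep2}, we see that the means of $L_1$
and $L_2$ over the parameters are at most
$\lambda^{-r-4}e^{(h-\chi)_+n}$ and $\lambda^{-r-4}e^{(h-2\chi)_+N}$.
By Fubini's theorem and Markov's inequality, we can fix the parameters
so that the means over $(y,\om)$ satisfy
\begin{equation}\label{lists}
\E L_1(y,\om^n)\le3\lambda^{-r-4}e^{(h-\chi)_+n},\qquad
\E L_2(y,\om^n)\le3\lambda^{-r-4}e^{(h-2\chi)_+N}.
\end{equation}

\emph{The entropies of $g$.} Let $x_0$ have law $\nu_g$ and be
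independent of $(y,\om)$, and let $x_k$ and $Z_k$ now refer to $g$. Let
$G$ be the event that $w=\om^n$ is good for $y$, $x_0\in K$ and
$|Z_n|\le n$. By Lemma~\ref{lsc}, for large $n$ its probability is at
least $1-4\eta$. On $G$ we have
$|x_k-\tilde y_k|\le2Te^{-\chi k+2\eps n}$. Together with
Lemma~\ref{dist} and~\eqref{cocycle}, this gives
\[
|x_n-X_1(w)|\le\delta_1,\qquad|Z_{2N}-X_2(w)|\le\delta_2.
\]
Let $\tau$ be the type of $w$ on $G$, and an additional symbol outside
$G$. On $G$, the values of $x_n$, $y$ and $\tau$ leave at most
$L_1(y,w)$ possibilities for $w$. Hence, by Lemma~\ref{add},
\[
n(h-h_F(g))=H(\om^n\mid x_n,y)\le H(\tau)+4\eta n\log m+\E\log L_1.
\]
The triple $(x_0,y,\om^{2N})$ determines $x_{2N}$ and is independent of
$\sigma^{2N}\om$. So in the same way
\begin{align*}
N(h-h_S(g))&=H(\om_{2N}\dots\om_{n-1}\mid Z_{2N},x_0,y,\om^{2N})\\
&\le H(\tau)+4\eta n\log m+\E\log L_2.
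\end{align*}
By~\eqref{lists} and Jensen's inequality,
\[
h_F(g)\ge\min\{h,\chi\}-C\sqrt\eta,\qquad
h_S(g)\ge\min\{h,2\chi\}-C\sqrt\eta,
\]
where $C$ depends only on $m$ and $r$. Since we can take $\eta$
arbitrarily small and then $n$ arbitrarily large, the proof is
complete.
\end{proof}

\section{The threshold}\label{sec-main}

Singularity for $h<\chi$ is a standard consequence of the bound
$h/\chi$ for the dimension of $\nu$ (compare~\cite{BS2}). We give a
direct argument, which also covers the case of equality.

\begin{proposition}\label{singular}
If $f\in\A^2$ and $h\le\chi$, then $\nu$ is singular.
\end{proposition}

\begin{proof}
Otherwise $\nu$ has a density $e^u$, where $u$ is finite $\nu$-almost
everywhere. Since $p_i(f_i)_*\nu\le\nu$, almost surely
\[
\xi:=u(x_1)-u(x_0)+\log f_{\om_0}'(x_0)-\log p_{\om_0}\ge0.
\]
We have $(u(x_n)-u(x_0))/n\to0$ in probability, so the Birkhoff Ergodic
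Theorem gives $\E\xi=h-\chi\le0$. Thus $\xi=0$ almost surely. It
follows that for $\nu$-almost every $x$ and all words $w$,
\begin{equation}\label{cob}
u(f_w(x))=u(x)+\log p_w-\log f_w'(x).
\end{equation}

Choose $T$ such that $f_i'\ge\sqrt{p_i}$ on $(-\infty,-T]$ for all $i$.
By Definition~\ref{adm}\eqref{a1}, the support of $\nu$ is not bounded
from below. So we can take $K=[-T',-T]$ with $\nu(K)>0$ and
$|K|>2\sup_{i,x}|f_i(x)-x|$.

Let $x$, $y$ and $\om$ be independent, with $x$ and $y$ distributed
according to $\nu$ conditioned on $K$. The laws of $f_\om^n(x)$ and
$f_\om^n(y)$ are bounded by $\nu/\nu(K)$. By Lemma~\ref{sync} and
Lusin's theorem, $u(f_\om^n(x))-u(f_\om^n(y))\to0$ in probability.
By~\eqref{cob} and Lemma~\ref{sync}, $|u(x)-u(y)|$ is then almost
surely bounded by a finite function of $\om$ alone. Hence $u$ is
bounded on $K$ outside a $\nu$-null set. Since $(f_w)_*\nu\ll\nu$, for
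$\nu$-almost every $x$ no point $f_w(x)$ belongs to this null set.

On the other hand, every point of $K$ is sent into $K$ by some $f_i$.
So for every $x\in K$ there are arbitrarily long words $w$ along which
the orbit of $x$ stays in $K$. For them~\eqref{cob} gives
$u(f_w(x))\le u(x)+\frac12\log p_w$, which tends to $-\infty$; a
contradiction.
\end{proof}

Now we can put everything together.

\begin{theorem}\label{main}
Let $4\le r\le\infty$.
\begin{enumerate}[(a)]
\item\label{m1} If $f\in\A^r$ and $h\le\chi(f)$, then $\nu_f$ is
singular.
\item\label{m2} The open set $\{f\in\A^r:h>\chi(f)\}$ has a subset,
open in the $C^4$ topology and dense in the $C^r$ topology, on which
$\nu_f$ is absolutely continuous.
\end{enumerate}
In particular, on an open and dense subset of $\A^r$ the measure
$\nu_f$ is absolutely continuous if and only if $h>\chi(f)$.
\end{theorem}

\begin{proof}
Statement~\eqref{m1} is Proposition~\ref{singular}. Set
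\[
\mathcal U=\bigcup_{1<s<2}
\{f\in\A^r:h_S(f)>s\chi(f),\ h_F(f)>d(s)\chi(f)\}.
\]
By Lemmas~\ref{cont} and~\ref{lsc} this set is $C^4$ open, and it is
contained in $\{h>\chi\}$ because $h_S\le h$. By
Theorem~\ref{criterion}, $\nu_f$ is absolutely continuous for
$f\in\mathcal U$.

If $f\in\mathcal D$ and $h>\chi(f)$, choose $s$ with
$1<s<\min\{2,h/\chi(f)\}$. Since $d(s)<1$ and $\chi$ is continuous, the
systems from Proposition~\ref{dense} eventually belong to
$\mathcal U$. They are of class $C^\infty$, and the proposition applies
to every finite order of smoothness, so this proves density also for
$r=\infty$.

For the last statement take the union of $\mathcal U$ and the interior
of $\{h\le\chi\}$.
\end{proof}

\begin{remark}
In the original coordinate we have $\chi\le\max_{i,x}(-\log f_i'(x))$.
Thus $h>\chi$ whenever all derivatives exceed $e^{-h}$, and in
particular for all admissible systems close to the identity. The
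piecewise linear pairs of~\cite{AM} have $p_1=p_2=1/2$ and slopes
$\frac1{2(1-c)}$ and $\frac1{2c}$, where $0<c<1/2$. Both slopes exceed
$1/2=e^{-h}$. Hence, after rounding off the corners, we get systems to
which Theorem~\ref{main}\eqref{m2} applies.
\end{remark}

\section{$C^1$ vs.\ smooth case}\label{sec-c1}

We return to the interval $[0,1]$. In the $C^1$ topology the Schwarzian
derivative gives no protection, because we can pass through piecewise
linear maps. Such maps have almost invariant, rapidly oscillating
functions, and we will use them to build a conjugacy that squeezes most
of the stationary measure into a small set. The Baire category scheme
is the usual one (compare~\cite{AB,CzS}).

\begin{lemma}\label{squeeze}
Let $\eta>0$, and let $\mathcal O_\eta$ be the set of $f\in\A^1$ for
which there is an open set $U\subset(0,1)$ of Lebesgue measure less
than $\eta$ with $\nu_f(U)>1-\eta$. Then $\mathcal O_\eta$ is open and
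dense in $\A^1$.
\end{lemma}

\begin{proof}
Openness follows from Lemma~\ref{cont}. Let $f\in\A^1$, and take a
transcendental number $a>1$ close to $1$. Interpolate each $f_i$
linearly on a fine partition, and replace each segment by two segments
whose slopes are consecutive integer powers of $a$. We get an
admissible system $g$ with $\sup|g_i'-f_i'|$ as small as we wish. It
consists of finitely many pieces of the form $x\mapsto a^jx+b$.

Set
\[
W_M(t)=\frac1{\sqrt M}\sum_{k=1}^M\cos(a^kt),\qquad u(x)=W_M(Rx).
\]
We have $|W_M(a^jt)-W_M(t)|\le2|j|/\sqrt M$. By Dirichlet's theorem,
for each $M$ there are arbitrarily large $R$ for which all the numbers
$Ra^kb$, $1\le k\le M$, are within $1/M$ of $2\pi\Z$. For such $R$,
\begin{equation}\label{almost}
|u\circ g_i-u|\le C/\sqrt M\quad\text{on }[0,1],
\end{equation}
where $C$ depends only on $g$. The numbers $a^k$ are rationally
independent. So, by Weyl's theorem, as $R\to\infty$ the distribution of
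$u$ on any fixed subinterval converges to that of
$M^{-1/2}\sum_{k=1}^M\cos\alpha_k$, with independent uniformly
distributed angles $\alpha_k$. As $M\to\infty$, this in turn converges
to the normal law with mean $0$ and variance $1/2$.

Take a finite family of more than $1/\eta$ disjoint compact intervals
$Y_l\subset\R$. Choose Lipschitz functions $\Psi_l\ge1$, equal to $1$
outside $Y_l$, whose means with respect to this normal law exceed
$2/\eta$. Now take $M$ large, and then $R$ large. For every $l$ we have
$c_l:=\int_0^1\Psi_l(u(x))\,dx>1/\eta$, and the $C^1$ diffeomorphism
\[
H_l(x)=\frac1{c_l}\int_0^x\Psi_l(u(t))\,dt
\]
is uniformly as close to the identity as we wish. Since the intervals
are disjoint, there is $l$ with $\nu_g(u^{-1}(Y_l))<\eta$. For this $l$
set
\[
\hat g_i=H_l\circ g_i\circ H_l^{-1},\qquad
U=H_l\big(\{x\in(0,1):u(x)\notin Y_l\}\big).
\]
The stationary measure of $\hat g$ is $(H_l)_*\nu_g$, and it gives $U$
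mass larger than $1-\eta$. The Lebesgue measure of $U$ is at most
$1/c_l<\eta$. Moreover,
\[
\hat g_i'(H_l(x))=g_i'(x)\,\frac{\Psi_l(u(g_i(x)))}{\Psi_l(u(x))}.
\]
The functions $\Psi_l$ were chosen before $M$, so by~\eqref{almost} the
fraction is uniformly close to $1$. As $f_i'$ is uniformly continuous,
$\hat g_i'$ is uniformly close to $f_i'$.

Finally, we round off the finitely many corners of the maps $\hat g_i$
on tiny intervals, keeping the derivatives close to $f_i'$. By
Lemma~\ref{cont}, the stationary measure of $U$ remains larger than
$1-\eta$. The resulting system belongs to $\mathcal O_\eta$ and is
$C^1$ close to $f$.
\end{proof}

\begin{theorem}\label{c1}
For $f$ in a dense $G_\delta$ subset of $\A^1$, the measure $\nu_f$ is
singular.
\end{theorem}

\begin{proof}
The space $\A^1$ is an open subset of a complete metric space. By
Lemma~\ref{squeeze}, the set $\bigcap_n\mathcal O_{1/n}$ is a dense
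$G_\delta$, and for its elements $\nu_f$ is singular.
\end{proof}

Thus every system in the set $\mathcal U$ has a $C^4$ neighborhood in
which all stationary measures are absolutely continuous, while in each
of its $C^1$ neighborhoods the generic stationary measure is singular.

\end{document}
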